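\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Global suitable weak solutions to the Navier--Stokes equations\\ for arbitrary data in $L^2_{\loc}$}
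\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bradshaw and Tsai, refining a theorem of Chae and Wolf, constructed global suitable weak solutions for discretely self-similar data in $L^2_{\loc}(\R^3)$. We show that the symmetry is not needed. Every divergence free field in $L^2_{\loc}(\R^3)$, however fast it grows, is the initial value of a global suitable weak solution of the unforced equations. Outside a compact set of times of measure zero, the solution has finite energy and its pressure is given by the usual singular integral. For smooth data the solution can be chosen without singular points. We obtain no bounds that are uniform in space. The main tool is a Runge approximation theorem for the nonlinear equations, proved by means of the Stokes drift of oscillating potential flows that are exponentially small near the origin.
\end{abstract}

\section{Introduction}

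We study the Cauchy problem for a viscous incompressible fluid with velocity $v$ and pressure $\pi$, in the absence of external forces:
\begin{equation}\label{NS}
\partial_tv-\Delta v+v\cdot\nabla v+\nabla\pi=0,\qquad \nabla\cdot v=0\qquad\text{in }\R^3\times(0,\infty).
\end{equation}
We use the notion of solution of Scheffer and Caffarelli--Kohn--Nirenberg \cite{CKN}.

\begin{definition}[Suitable weak solutions]\label{def.suitable}
Let $v_0\in L^2_{\loc}(\R^3)$ be divergence free. A distributional solution $(v,\pi)$ of \eqref{NS} is a global suitable weak solution with data $v_0$ if:
\begin{enumerate}
\item $v\in L^\infty(0,T;L^2(K))\cap L^2(0,T;H^1(K))$ and $\pi\in L^{3/2}(K\times(0,T))$ for all compact $K\subset\R^3$ and all $T>0$,
\item $v(t)\to v_0$ in $L^2_{\loc}(\R^3)$ as $t\to0^+$,
\item for all non-negative $\varphi\in C_c^\infty(\R^3\times(0,\infty))$,
\begin{equation}\label{LEI}
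2\iint|\nabla v|^2\varphi\le\iint|v|^2(\partial_t\varphi+\Delta\varphi)+\iint(|v|^2+2\pi)\,v\cdot\nabla\varphi .
\end{equation}
\end{enumerate}
\end{definition}

This definition places no restriction on $v_0$ at infinity, but the known existence theorems do. Leray's construction \cite{Leray} covers $v_0\in L^2$. Lemari\'e-Rieusset \cite{LR} obtained solutions for a short time when $v_0\in L^2_{\uloc}$, and for all time when $v_0$ lies in the closure of the test functions in that space; see also \cite{KiSe}. Kwon and Tsai \cite{KT} replaced decay of the data by decay of its oscillation, and Basson \cite{Basson} treated almost every sample of a homogeneous random field. Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FL} allowed $(1+|x|)^{-1}v_0\in L^2$, and Bradshaw, Kukavica and Tsai \cite{BKT} allowed $\int_{B_R}|v_0|^2=o(R^2)$. Here and below $B_R$ is the ball of radius $R$ about the origin. The exponent $2$ is where the cubic flux in \eqref{LEI} overtakes the energy: a vortex of unit size and energy $R^2$ travels a distance $R$ in unit time. To our knowledge, global existence in the sense of Definition \ref{def.suitable} was not known even for general bounded smooth data.

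A second line of work uses scaling symmetry \cite{JS,BT1}. Chae and Wolf \cite{CW} constructed solutions for all discretely self-similar data in $L^2_{\loc}$. Bradshaw and Tsai \cite{BT} then showed that such data admit solutions in the sense of Definition \ref{def.suitable}, with pressure
\begin{equation}\label{pressure}
\pi(x,t)=-\frac13|v(x,t)|^2+\mathrm{p.v.}\!\int K_{ij}(x-y)\,(v_iv_j)(y,t)\,dy,
\end{equation}
where $K_{ij}=\partial_i\partial_j(4\pi|x|)^{-1}$. In their proof, self-similarity is what controls the energy entering a ball from outside. Our main result removes this hypothesis and puts nothing in its place.

\begin{theorem}\label{thm.main}
Let $v_0\in L^2_{\loc}(\R^3)$ be divergence free and let $\varepsilon>0$. Then \eqref{NS} has a global suitable weak solution $(v,\pi)$ with data $v_0$. Moreover, there is a compact set $\cT\subset[0,\varepsilon]$ of measure zero such that
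\[
v\in L^\infty(J;L^2(\R^3))\cap L^2(J;H^1(\R^3))
\]
for every compact interval $J\subset(0,\infty)\setminus\cT$. For almost every $t>0$, the pressure is given by \eqref{pressure} up to an additive constant.
\end{theorem}

The proof rests on an approximation theorem, for which we need some terminology. Write $\cN(U)=\partial_tU-\Delta U+U\cdot\nabla U$, and let $\PP$ be the Leray projection.

\begin{definition}\label{def.flow}
A \emph{flow} on a compact interval $I$ is a divergence free field $U$ on $\R^3\times I$ such that
\[
\|U\|_{k,r}:=\|U\|_{H^1(I;H^k(B_r))}<\infty\qquad\text{for all }k,r .
\]
It \emph{solves the equations in $B_R$} if $\curl\cN(U)=0$ in $B_R\times I$. It is \emph{free} on an interval $J\subset I$ if $U\in H^1(J;H^k(\R^3))$ for all $k$ and $\PP\cN(U)=0$ on $J$.
\end{definition}

A free flow is a smooth finite energy solution with pressure \eqref{pressure}. A flow that solves the equations in every ball is a solution of \eqref{NS} with pressure in $L^2(I;H^k_{\loc})$ for all $k$. All its spatial derivatives are continuous, and it satisfies \eqref{LEI} with equality.

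\begin{theorem}[Runge theorem]\label{thm.runge}
Let $U$ be a flow on $[0,\tau]$ that solves the equations in $B_R$ and is free near $t=\tau$. Let $0<r<R$, $k\in\mathbb N$ and $\delta>0$. Then there is a flow $v$ that solves the equations in all of $\R^3$ and satisfies
\[
v(0)=U(0),\qquad v(\tau)=U(\tau),\qquad \|v-U\|_{k,r}\le\delta .
\]
Moreover, there is a compact set $\cT\subset[0,\tau]$ of measure zero such that $v$ is free on every compact subinterval of $[0,\tau]\setminus\cT$.
\end{theorem}

\begin{corollary}\label{cor.smooth}
If $v_0$ is smooth, then the solution in Theorem \ref{thm.main} can be chosen to be a flow on every interval $[0,T]$. In particular it has no singular points.
\end{corollary}

\noindent\emph{Comments on Theorems \ref{thm.main} and \ref{thm.runge}}
\begin{enumerate}
\item Theorem \ref{thm.main} gives the conclusions of \cite[Theorem 1.2]{BT}, apart from the self-similarity of the solution and the normalization of the pressure, for all data for which Definition \ref{def.suitable} makes sense. This includes all of $L^\infty$ and $L^2_{\uloc}$.

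\item We do not claim that $v$ is a local Leray solution. There is no bound on the energy of unit balls that is uniform in their centers, and no bound on $\|v(t)\|_{L^2}$ near $\cT$. At those times the fluid exchanges energy with spatial infinity, like Tychonoff's solutions of the heat equation. Thus the global existence of local Leray solutions for data in $L^2_{\uloc}$ is not settled here. Nor does Corollary \ref{cor.smooth} settle the regularity problem, which asks for bounded energy.

\item Uniqueness fails in this class, even though \eqref{pressure} holds for almost every $t$. To see this, let $a\ne0$ be a divergence free test field vanishing in $B_1$. Apply Theorem \ref{thm.runge} to the flow that equals $ta$ for $t\le1$ and is then free for a short time. The result is a nonzero solution with zero data.

\item Any smooth solution in $\overline{B_R}\times[0,\tau]$ can be cut off in space and then continued freely for a short time. So Theorem \ref{thm.runge} implies that solutions on $\R^3$ are dense among local solutions in a ball. Results of this kind are known for the heat equation \cite{Jones} and the linear Stokes system \cite{HS}. We know of none for \eqref{NS}.

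\item The closest nonlinear results are the global controllability theorems of Coron \cite{Coron} and Fursikov and Imanuvilov \cite{FI}. They steer a fluid by a force supported outside a given region, at the price of very large velocities inside it. We need the steering to be almost invisible in $B_r$, since otherwise the local energy bounds are lost. In another direction, Cheskidov and Hou \cite{CH} recently constructed solutions on the torus that are smooth for $t>0$ and have arbitrary distributions as data. Their setting and method differ from ours.
\end{enumerate}

To prove Theorem \ref{thm.main}, we delete the far part of the velocity at a sequence of times tending to zero, before it can reach the origin. Theorem \ref{thm.runge} then replaces each deletion by a solution of \eqref{NS}. This is done in \S\ref{sec.construction}.

The main step toward Theorem \ref{thm.runge} is to enlarge the ball in which a flow solves the equations (\S\ref{sec.enlarge}). We first allow the velocity that transports the vorticity to differ from the true velocity in a shell. The problem is then essentially linear and is solved by duality. Next we realize this difference as the Stokes drift of a rapidly oscillating potential flow. A harmonic field that is exponentially small in $B_r$ and effective in the shell is exponentially large farther out. Averaging keeps this size out of the stability constants. In \S\ref{sec.pressure} we restore \eqref{pressure}, match the final state exactly, and iterate.

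The duality argument is that of Lax and Malgrange. Transport of vorticity by a Stokes drift goes back to Craik and Leibovich \cite{CL}, and the generation of Lie brackets by oscillation is standard in control theory \cite{SL}. We also use the harmonic exponentials of Calder\'on \cite{Cal}, approximation by incomplete polynomials \cite{Lorentz}, and Nash's decomposition of symmetric matrices \cite{Nash}.

\section{Cut-off operators and a perturbation lemma}\label{sec.prelim}

For a divergence free field $z$ on $B_b$, let $\cA z(x)=\int_0^1s\,z(sx)\times x\,ds$. Then $\curl\cA z=z$. The operator $\cA$ is bounded on $H^k(B_b)$ for every $k\ge0$, because $\int_0^1s\cdot s^{-3/2}ds<\infty$. If $z$ vanishes in a ball $B_a$, so does $\cA z$. For $a<b$, fix $\chi\in C_c^\infty(B_b)$ equal to $1$ on $B_a$ and set
\[
\cC_{a,b}z=\curl(\chi\cA z)=\chi z+\nabla\chi\times\cA z .
\]
This field is divergence free, is supported in $B_b$, and equals $z$ in $B_a$. Its $H^k$ and $C^k$ norms are bounded by those of $z$ on $B_b$.

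In the rest of this section and in \S\ref{sec.enlarge} we work on the torus $\T=\R^3/8\mathbb Z^3$, which contains $B_3$. A field on $\T$ is \emph{exact} if it is divergence free and has mean zero. Let $\cB=\curl(-\Delta)^{-1}$. For exact $q$, the field $\cB q$ is divergence free, $\curl\cB q=q$, and $\|\cB q\|_{H^{k+1}}\le C\|q\|_{H^k}$. We write
\[
[a,b]=a\cdot\nabla b-b\cdot\nabla a,\qquad E(b,\omega)=\partial_t\omega-\Delta\omega+[b,\omega].
\]
For divergence free fields, $[a,b]=\curl(b\times a)$ is exact, and $E(u,\curl u)=\curl\cN(u)$. On a time interval $(0,\tau)$ put
\[
\cF^k=L^2_tH^k,\qquad \cE^k=L^2_tH^{k+2}\cap H^1_tH^k\subset C_tH^{k+1},\qquad \cE=\bigcap_k\cE^k .
\]
Let $\cE_0^k$ consist of the exact fields in $\cE^k$ that vanish at $t=0$. For $k\ge2$,
\begin{equation}\label{product}
\|[a,b]\|_{\cF^k}\le C\|a\|_{\cF^{k+1}}\|b\|_{L^\infty_tH^{k+1}} .
\end{equation}

\begin{lemma}\label{lem.pert}
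Let $k\ge2$ and let $b,\omega\in\cE$ be divergence free. Let $\cK_t$ be linear operators from exact to divergence free fields, bounded on $H^{k+1}$ and continuous in $t\in[0,\tau]$. There are $\eta_0,C_*>0$, depending only on these objects, with the following property. Suppose that $\cR$ maps the unit ball of $\cE_0^k$ into the exact fields of $\cF^k$, and that $\|\cR(0)\|_{\cF^k}$ and the Lipschitz constant of $\cR$ are at most $\eta\le\eta_0$. Then
\begin{equation}\label{pert}
\partial_ty-\Delta y+[b,y]+[\cK_ty,\omega+y]=\cR(y)
\end{equation}
has a solution $y\in\cE_0^k$ with $\|y\|_{\cE^k}\le C_*\eta$.
\end{lemma}

\begin{proof}
The map $y\mapsto[b,y]+[\cK_ty,\omega]$ is bounded from $H^{k+1}$ to $H^k$, uniformly in $t$. By the energy method and Gronwall's inequality, the linear part of the left side of \eqref{pert} is an isomorphism from $\cE_0^k$ onto the exact fields of $\cF^k$. The term $[\cK_ty,y]$ is a bounded quadratic map by \eqref{product}. The contraction principle now applies.
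\end{proof}

\section{Enlarging the ball in which the equations hold}\label{sec.enlarge}

\begin{proposition}\label{prop.enlarge}
For every $r\in(0,1)$ there is $d\in(0,\frac1{10})$ with the following property. Let $0<\tau_1<\tau$. Let $U$ be a flow on $[0,\tau]$ that solves the equations in $B_1$, and also in $B_2$ for $t>\tau_1$. Then for all $k\ge2$ and $\delta>0$ there is a flow $V$ that solves the equations in $B_{1+d}$ and satisfies
\[
V(0)=U(0),\qquad \|V-U\|_{k,r}+\|V(\tau)-U(\tau)\|_{H^k(B_2)}\le\delta .
\]
\end{proposition}

We first fix $d$. Choose $\rho<\rho'<\rho''<1$ with $r<\rho^5$. Put $\Theta=(1+3d)/\rho$, and take $d$ so small that
\begin{equation}\label{choice}
\frac r\rho<\Theta^{-4},\qquad \exp\Big(-\frac{1-\rho''}{42\,d}\Big)\le5^{-14}.
\end{equation}
In particular $\rho''<1-4d$. Throughout this section $u=\cC_{2,3}U$, regarded as an element of $\cE$ on $\T$.

\subsection{Moving the force outward}

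The first lemma pushes the force out to $|x|\ge\frac32$. In exchange, the transporting field $b$ need not have curl $\omega$ outside $B_{1-d}$.

\begin{lemma}\label{lem.force}
For every $\delta>0$ there are a divergence free $b\in\cE$ and an exact $\omega\in\cE$ such that:
\begin{enumerate}
\item $G:=E(b,\omega)$ vanishes in $B_{3/2}\times(0,\tau)$,
\item $D:=\omega-\curl b$ vanishes in $B_{1-d}\times[0,\tau]$, and on all of $\T$ at $t=0$ and $t=\tau$,
\item $b(0)=u(0)$ and $\|b-u\|_{H^1_tH^k(\T)}\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\curl u$ and $F=E(u,\Omega)$. Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and put $f=\chi\cA F$. Then $f$ vanishes in $B_1$ and for $t>\tau_1$, and $F-\curl f$ vanishes in $B_{3/2}$. Let $O=\T\setminus\overline{B_{3/2}}$. For $g\in C_c^\infty(O\times(0,\tau_1))$, let $z\in\cE$ be the exact solution of the linear problem
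\[
E(u,z)=\curl(g-f),\qquad z(0)=0 .
\]
We claim that for every $\eta>0$ one can choose $g$ so that
\begin{equation}\label{linrunge}
\|z\|_{L^2(B_1\times(0,\tau_1))}+\|z(\tau_1)\|_{L^2(\T)}\le\eta .
\end{equation}

Given $h\in L^2(B_1\times(0,\tau_1))$, extended by zero, and $\psi_1\in L^2(\T)$, let $\psi$ solve the adjoint problem
\[
-\partial_t\psi_j-\Delta\psi_j-u\cdot\nabla\psi_j-\psi_i\partial_ju_i=h_j,\qquad\psi(\tau_1)=\psi_1 .
\]
With $\zeta=\curl\psi$ we have
\[
\iint z\cdot h+\int z(\tau_1)\cdot\psi_1=\iint(g-f)\cdot\zeta .
\]
By the Hahn--Banach theorem, it suffices to show that $\iint f\cdot\zeta=0$ whenever $\zeta$ vanishes in $O\times(0,\tau_1)$.

Note that $u\cdot\nabla\psi+\psi_i\nabla u_i=\nabla(u\cdot\psi)+\zeta\times u$. Hence, in $(\T\setminus\overline{B_1})\times(0,\tau_1)$, the field $\zeta$ is smooth in $x$ and satisfies $\partial_t\zeta+\Delta\zeta+[u,\zeta]=0$. We use unique continuation in the form of \cite[Theorem 4.1]{ESS}. Suppose that a bounded vector field $\zeta\in W^{2,1}_2(B\times(t_0,t_1))$, where $B$ is a ball with center $x_0$, satisfies $|\partial_t\zeta+\Delta\zeta|\le C(|\zeta|+|\nabla\zeta|)$ and vanishes near $(x_0,t_0)$. Then $\zeta(\cdot,t_0)=0$ in $B$. Applying this for all $t_0$ along chains of balls, we find that $\zeta=0$ outside $\overline{B_1}$. Since $f=0$ in $B_1$, the claim follows.

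Fix $\tau_*\in(\tau_1,\tau)$. We have $E(u,z)=0$ in $B_1\times(0,\tau)$, with zero initial data, and also in $\T\times(\tau_1,\tau)$. Parabolic estimates and \eqref{linrunge} therefore show that the $\cE^k$ norms of $z$ on the two sets
\begin{equation}\label{sets}
B_{1-d/2}\times(0,\tau)\qquad\text{and}\qquad\T\times(\tau_*,\tau)
\end{equation}
are at most $C\eta$, with $C$ independent of $g$. Elsewhere $z$ may be very large.

Let $\cC=\cC_{1-d,1-d/2}$. Let $\vartheta(t)$ be smooth, with $\vartheta=0$ for $t\le\tau_*$ and $\vartheta(\tau)=1$. Define
\[
\cK_t=(1-\vartheta(t))\,\cC\cB\cC+\vartheta(t)\,\cB .
\]
For exact $q$ we have $\curl\cK_tq=q$ in $B_{1-d}$, and on all of $\T$ when $t=\tau$. We seek
\[
\omega=\Omega+z+y,\qquad b=u+\cK_t(z+y),\qquad y\in\cE_0^k,
\]
such that $E(b,\omega)=F+\curl(g-f)$. Items 1 and 2 then hold. The equation for $y$ is \eqref{pert}, with coefficients $(u,\Omega)$ and
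\[
\cR(y)=-[\cK_tz,\Omega+z+y]-[\cK_ty,z].
\]
For $t\le\tau_*$, the field $\cK_tq$ is supported in $B_{1-d/2}$ and depends only on the values of $q$ there. So $\cR$ and $b$ involve $z$ only on the sets \eqref{sets}. For small $\eta$, Lemma \ref{lem.pert} gives a solution with $\|y\|_{\cE^k}\le C\eta$, and item 3 follows. Finally, if $y\in\cE^j$ with $j\ge k$, then all the brackets in the equation belong to $\cF^{j+1}$. Hence $y\in\cE$.
\end{proof}

\subsection{Brackets of harmonic gradients}

From now on $N$ is a large integer and $Q=5^N$. Constants in $O(\cdot)$ may depend on the number of derivatives and on everything chosen before $N$, but not on $N$.

\begin{lemma}\label{lem.brackets}
Let $c\in\cE$ be divergence free and vanish in $B_{1-3d}$, and let $\eta>0$. For all large $N$ there are smooth real fields $X_l,Y_l$ on $\R^3\times[0,\tau]$, where $l$ takes $O(N)$ values, with the following properties. They vanish near $t=0$ and $t=\tau$, they are gradients of harmonic functions for each $t$, and
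\[
\Big\|c-\sum_l[X_l,Y_l]\Big\|_{L^2_tH^{k+1}(B_{1+3d})}\le\eta .
\]
Each space-time derivative of $X_l$ and $Y_l$, including that of order zero, is $O(4^N)$ in $B_{1+3d}$ and $O(4^NQ^{-14})$ in $B_{\rho''}$.
\end{lemma}

\begin{proof}
We have $c=\curl\cA c$ in $B_2$, and $\cA c$ vanishes in $B_{1-3d}$. By a finite partition of unity we may assume that $c=\curl A$ in $B_{1+3d}$, where $A$ is supported in $B_2\cap\{\nu\cdot x>1-4d\}$ for some unit vector $\nu$. Put
\[
x_*=(1+3d)\nu,\qquad\sigma(x)=\exp\Big(\frac{\nu\cdot(x-x_*)}{7d}\Big).
\]
In $B_{1+3d}$ we have $0<\sigma\le1$, and $A=0$ where $\sigma\le1/e$. Expand $A$ in a Fourier series in the variables orthogonal to $\nu$, and approximate the coefficients in time. In this way $A$ is approximated in $L^2_tC^{k+2}(\overline{B_{1+3d}})$ by the real part of a finite sum of terms
\[
a(t)\,g(\sigma)\,e^{i\xi'\cdot x}.
\]
Here $a\in C_c^\infty((0,\tau);\mathbb C^3)$, the vector $\xi'$ is real and orthogonal to $\nu$, and $g\in C^\infty([0,1])$ vanishes on $[0,\frac13]$. We fix this sum and treat one term.

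The Bernstein polynomials of $g$ converge to $g$ in $C^{k+2}([0,1])$. Since $g$ vanishes on $[0,\frac13]$, they have the form
\[
\sum_{m=0}^Ng\Big(\frac mN\Big)\binom Nm\sigma^m(1-\sigma)^{N-m}=\sum_{N/3\le j\le N}\gamma_j\sigma^j,\qquad\sum_j|\gamma_j|\le3^N\|g\|_\infty .
\]
It remains to write each of the fields
\begin{equation}\label{term}
\curl\big(\gamma_ja\,\sigma^je^{i\xi'\cdot x}\big)=\gamma_j(\xi\times a)\,e^{\xi\cdot(x-x_*)},\qquad\xi=\frac j{7d}\,\nu+i\xi',
\end{equation}
as a sum of brackets. Dot products are understood to be complex bilinear.

For large $N$ we have $\xi\cdot\xi=\mu^2$, where $\mu>0$ is comparable to $N$. Let $e_1$ be a real unit vector orthogonal to $\nu$ and $\xi'$, and let $e_2=\mu^{-1}\xi\times e_1$. Then $e_m\cdot\xi=0$, $e_m\cdot e_n=\delta_{mn}$ and $|e_m|=O(1)$. Consequently $\xi\times a=\sum_m((\xi\times a)\cdot e_m)e_m$. For $m=1,2$ set
\[
\zeta_\pm=\tfrac12(\xi\pm i\mu e_m),\qquad Z_\pm=\nabla e^{\zeta_\pm\cdot(x-x_*)} .
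\]
Since $\zeta_\pm\cdot\zeta_\pm=0$, the fields $Z_\pm$ are gradients of harmonic functions. Moreover
\[
[Z_-,Z_+]=(\zeta_-\cdot\zeta_+)(\zeta_+-\zeta_-)\,e^{\xi\cdot(x-x_*)}=\frac{i\mu^3}2\,e_m\,e^{\xi\cdot(x-x_*)} .
\]
So \eqref{term} is a sum of two brackets $[\alpha(t)Z_-,\vartheta(t)Z_+]$. Here $\alpha$ and its derivatives are $O(3^N)$, and $\vartheta\in C_c^\infty(0,\tau)$ equals $1$ on the support of $a$. The real part of each such bracket is a sum of two brackets of real harmonic gradients.

Finally, $\operatorname{Re}(i\mu e_1)=0$ and $\operatorname{Re}(i\mu e_2)=-\xi'\times e_1$. Thus $\operatorname{Re}\zeta_\pm=\frac j{14d}\nu+O(1)$, and in $B_{1+3d}$
\[
|\nabla^nZ_\pm|=O(N^{n+1})\,\sigma^{j/2}\le O(N^{n+1})\,\sigma^{N/6}.
\]
In $B_{\rho''}$ we have $\sigma^{N/6}\le Q^{-14}$ by \eqref{choice}. This gives the stated bounds.
\end{proof}

\subsection{Removing the defect by a Stokes drift}

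The oscillations will make the vorticity in the shell vary rapidly in time. Under the Biot--Savart law this would create a large pressure in $B_r$. We therefore use a second right inverse of the curl. Let $\Pi_M$ denote the Taylor polynomial of degree $M$ at the origin, and let $\cC_1=\cC_{1+d,1+2d}$. For exact $q$ put
\[
\cB_Mq=\cB q-\cC_1\Pi_M\cB(q-\cC_{\rho,\rho'}q).
\]

\begin{lemma}\label{lem.BS}
The field $\cB_Mq$ is divergence free, and $\curl\cB_Mq=q$ in $B_{1+d}$. With constants independent of $M$,
\begin{align*}
\|\cB_Mq\|_{H^{j+1}(\T)}&\le C_j\Theta^M\|q\|_{H^j(\T)},\\
\|\cB_Mq\|_{H^{j+1}(B_r)}&\le C_j\Theta^{-4M}\|q\|_{H^j(\T)}+C_j\|q\|_{H^j(B_{\rho'})}.
\end{align*}
\end{lemma}

\begin{proof}
In $B_\rho$, the field $h=\cB(q-\cC_{\rho,\rho'}q)$ is the gradient of a harmonic function. So are its homogeneous Taylor components $h_n$. They are orthogonal in $L^2(B_a)$ for each $a$, and
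\[
\|h_n\|_{L^2(B_a)}=(a/\rho)^{n+3/2}\|h_n\|_{L^2(B_\rho)} .
\]
Taking $a=1+3d$ and using interior estimates for harmonic functions gives the first bound. In $B_r$ we have $\cB_Mq=\cB\cC_{\rho,\rho'}q+(h-\Pi_Mh)$. Taking $a=\rho\Theta^{-4}$, which exceeds $r$ by \eqref{choice}, gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.enlarge}]
Fix $b,\omega,G,D$ as in Lemma \ref{lem.force}, with $b-u$ as small as we wish. We will choose a small $\eta$ and then a large $N$. Constants denoted by $C_*$ depend on $b,\omega,k$ and the radii, but not on $\eta$ or $N$.

\emph{Step 1: the drift.} In $B_{1-d}$, the field $\cB D$ is the gradient of a harmonic function. Let $c=\cB D-\cC_1\Pi_{M_0}\cB D$, with $M_0$ so large that $\|c\|_{k+1,1-2d}\le\eta$. Then $\curl c=D$ in $B_{1+d}$, and $c(0)=c(\tau)=0$.

Apply Lemma \ref{lem.brackets} to $\cC_{1-3d,1-2d}\,c-c$. Replace the resulting fields $X_l,Y_l$ by their images under $\cC_{1+2d,1+3d}$, keeping the same names. They are now divergence free fields on $\T$, supported in $B_{1+3d}$ and unchanged in $B_{1+2d}$. Put
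\[
S=\sum_l[X_l,Y_l],\qquad c^\sharp=-S+\cC_1(c+S).
\]
Then $c^\sharp=c$ in $B_{1+d}$, $c^\sharp(0)=c^\sharp(\tau)=0$, and
\begin{equation}\label{drift}
\|c^\sharp+S\|_{\cF^{k+1}}\le C_*\eta .
\end{equation}

\emph{Step 2: the oscillation.} Number the pairs $l=1,2,\dots$ and define
\begin{align*}
\Xi_1(s,t)&=\sum_l\sqrt{2/l}\,\big(X_l(t)\cos ls+Y_l(t)\sin ls\big),\\
\Xi_2(s,t)&=\int_0^s\big(\tfrac12[\Xi_1,\partial_s\Xi_1]-S\big)\,ds' .
\end{align*}
The mean of $\frac12[\Xi_1,\partial_s\Xi_1]$ over $s\in[0,2\pi]$ is $S$, so $\Xi_2$ is periodic in $s$. Each derivative of $\Xi_1$ is $O(Q)$, and each derivative of $\Xi_2$ is $O(Q^2)$. In $B_{\rho''}$ the derivatives of both are $O(Q^{-13})$. Set
\[
\Xi(t)=Q^{-4}\Xi_1(Q^8t,t)+Q^{-8}\Xi_2(Q^8t,t),\qquad W(t)=Q^4(\partial_s\Xi_1)(Q^8t,t).
\]
In $B_{1+2d}$ the field $W$ is a potential flow. In every spatial $C^j$ norm, $\Xi=O(Q^{-3})$ and $\partial_t\Xi=O(Q^5)$.

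For fixed $t$, let $\phi=\exp\Xi(t)$ be the time-one map of the autonomous field $\Xi(t)$. It preserves volume. It is the identity outside $B_{1+3d}$, and everywhere for $t$ near $0$ and $\tau$. Write $\phi_*$ for the push-forward of vector fields and $\phi^*$ for its inverse. These maps preserve brackets and divergence free fields. The field $q_\theta=(\exp\theta\Xi)_*q$ solves $\partial_\theta q_\theta+[\Xi,q_\theta]=0$. Hence $\phi_*$ and $\phi^*$ preserve exact fields, and
\begin{equation}\label{nearid}
\|(\phi_*-1)q\|_{H^j}+\|(\phi^*-1)q\|_{H^j}=O(Q^{-3})\,\|q\|_{H^{j+1}} .
\end{equation}
Also, $\phi^*\Delta\phi_*-\Delta$ is a second order differential operator whose coefficients are $O(Q^{-3})$ in every $C^j$ norm.

The velocity $\beta=(\partial_t\phi)\circ\phi^{-1}$ is divergence free. In every spatial $C^j$ norm,
\begin{equation}\label{beta}
\begin{split}
\beta=\int_0^1(\exp\theta\Xi)_*\partial_t\Xi\,d\theta&=\partial_t\Xi-\tfrac12[\Xi,\partial_t\Xi]+O(Q^{-1})\\
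&=W-S+O(Q^{-1}).
\end{split}
\end{equation}
The last equality follows from the definition of $\Xi_2$. For any time dependent field $\tilde\omega$,
\begin{equation}\label{transport}
\partial_t(\phi_*\tilde\omega)+[\beta,\phi_*\tilde\omega]=\phi_*\partial_t\tilde\omega .
\end{equation}

\emph{Step 3: the exact solution.} Choose $M$ with $\Theta^M\le Q^2<\Theta^{M+1}$. For $y\in\cE_0^k$ put
\begin{gather*}
\tilde\omega=\omega+y,\qquad\omega'=\phi_*\tilde\omega,\qquad q=(\phi_*-1)\tilde\omega,\\
u'=b+c^\sharp+W+\cB y+\cB_Mq .
\end{gather*}
In $B_{1+d}$ we have $\curl u'=\curl b+D+y+q=\omega'$. We choose $y$ so that $E(u',\omega')=G$ on $\T$. Since $G$ vanishes in $B_{3/2}$, we have $\phi^*G=G$. By \eqref{transport}, the required equation is therefore
\[
\partial_t\tilde\omega-\phi^*\Delta\phi_*\tilde\omega+[\phi^*(u'-\beta),\tilde\omega]=G .
\]
Subtracting $E(b,\omega)=G$ gives \eqref{pert}, with $\cK_t=\cB$ and
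\begin{align*}
\cR(y)&=(\phi^*\Delta\phi_*-\Delta)\tilde\omega-[e,\tilde\omega],\\
e&=(\phi^*-1)(b+\cB y)+\phi^*\big\{(c^\sharp+S)+(W-S-\beta)+\cB_Mq\big\}.
\end{align*}
The field $e$ is divergence free and affine in $y$. By Lemma \ref{lem.BS} and \eqref{nearid},
\[
\|\cB_Mq\|_{\cF^{k+1}}=O(Q^2\cdot Q^{-3})\,\|\tilde\omega\|_{\cF^{k+1}} .
\]
Together with \eqref{product} and \eqref{drift}--\eqref{beta}, this shows that $\|\cR(0)\|_{\cF^k}$ and the Lipschitz constant of $\cR$ on the unit ball are at most $C_*\eta+O(Q^{-1})$. The constants in Lemma \ref{lem.pert} depend only on $b$, $\omega$ and $k$. So for $\eta$ small, and then $N$ large, there is a solution with $\|y\|_{\cE^k}\le C_*\eta$.

If $\omega'\in\cE^j$ with $j\ge k$, then $u'\in L^\infty_tH^{j+2}$. The equation $E(u',\omega')=G$ then gives $\omega'\in\cE^{j+1}$. Thus $u'\in\cE$, and $\curl\cN(u')=0$ in $B_{1+d}$.

\emph{Step 4: the estimates.} At the endpoints, $u'(0)=b(0)=u(0)$ and $u'(\tau)=b(\tau)+\cB y(\tau)$. In $B_r$,
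\[
u'-b=c+W+\cB y+\cB_Mq .
\]
Here $\|c\|_{k,r}+\|\cB y\|_{k,r}\le C_*\eta$ and $\|W\|_{k,r}=O(Q^{12}\cdot Q^{-13})$. For the last term, \eqref{transport} gives
\[
\partial_tq=(\phi_*-1)\partial_t\tilde\omega-[\beta,\phi_*\tilde\omega].
\]
We have $\beta=O(Q^5)$ on $\T$. By the integral formula in \eqref{beta}, $\beta=O(Q^{-9})$ in $B_{\rho'}$. So the $H^1_tH^{k-1}$ norm of $q$ is $O(Q^5)$ on $\T$ and $O(Q^{-3})$ on $B_{\rho'}$. Since $\Theta^{-4M}=O(Q^{-8})$, Lemma \ref{lem.BS} yields $\|\cB_Mq\|_{k,r}=O(Q^{-3})$.

Hence $\|u'-u\|_{k,r}$ and $\|u'(\tau)-u(\tau)\|_{H^k(\T)}$ can be made arbitrarily small. The flow $V=U+\cC_{2,3}(u'-u)$ on $\R^3$ equals $u'$ in $B_2$ and has the required properties.
\end{proof}

\section{A Runge theorem with a pressure formula}\label{sec.pressure}

\subsection{Switching the force off}

We next make a flow free for half of the time. Simply switching its force on and off would change $\partial_tV$ in $B_r$ by a harmonic gradient of order one. We first cancel this gradient by the pressure of distant oscillations.

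\begin{lemma}\label{lem.free}
Let $0<r<R'<R$, and let $V$ be a flow on $[0,\tau]$ that solves the equations in $B_R$. For all $k$ and $\delta>0$ there are $n\in\mathbb N$ and a flow $V'$ that solves the equations in $B_{R'}$, such that
\[
V'(0)=V(0),\qquad\|V'-V\|_{k,r}+\|V'(\tau)-V(\tau)\|_{H^k(B_{R'})}\le\delta,
\]
and $V'$ is free on the intervals $[\frac{2j-1}{2n}\tau,\frac{2j}{2n}\tau]$ for $1\le j\le n$.
\end{lemma}

\begin{proof}
Let $V_1=\cC_{R,2R}V$. In $B_R$ we have $\PP\cN(V_1)=\nabla h$, with $h$ harmonic in $x$. Choose $\tilde h$ smooth, harmonic in $x$, and vanishing near $t=0$ and $t=\tau$, such that
\[
\|\nabla(h-\tilde h)\|_{L^2_tH^k(B_r)}\le\delta/4 .
\]
Let $\chi\in C_c^\infty(B_R)$ equal $1$ near $\overline{B_{R'}}$. The function $\Delta(\chi\tilde h)$ is supported in the shell $\Sigma=B_R\setminus\overline{B_{R'}}$ and is orthogonal to affine functions of $x$. Bogovskii's operator is a linear right inverse of the divergence that maps mean-zero functions in $C_c^\infty(\Sigma)$ into $C_c^\infty(\Sigma)$; see \cite[Section III.3]{Galdi}. Applying it twice and symmetrizing, we obtain a symmetric tensor $\Gamma\in C_c^\infty(\Sigma\times(0,\tau))$ with $\dv\dv\Gamma=\Delta(\chi\tilde h)$. Then
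\[
\PP\dv\Gamma=\dv\Gamma-\nabla(\chi\tilde h)=-\nabla\tilde h\qquad\text{in }B_{R'} .
\]

Let $\kappa\in C_c^\infty(\Sigma\times(0,\tau))$ equal $1$ on the support of $\Gamma$. Let $e_1,\dots,e_9$ be the three coordinate vectors and the six vectors $(e_i\pm e_l)/\sqrt2$, $1\le i<l\le3$. For a large constant $\Lambda$,
\[
\Lambda I+\Gamma=\sum_j\gamma_j\,e_j\otimes e_j,
\]
where the coefficients $\gamma_j$, namely $\Lambda/3+\Gamma_{ii}$ and $\Lambda/3\pm\Gamma_{il}$, are positive. Choose unit vectors $\nu_j\perp e_j$ and put
\[
w_m=\curl\sum_{j=1}^9\frac{\kappa\sqrt{2\gamma_j}}{mj}\,\sin(mj\,\nu_j\cdot x)\;e_j\times\nu_j .
\]
These fields are uniformly bounded and supported in a fixed compact subset of $\Sigma\times(0,\tau)$. For each $t$, as $m\to\infty$,
\[
w_m\rightharpoonup0,\qquad w_m\otimes w_m\rightharpoonup\Lambda\kappa^2I+\Gamma .
\]
The kernel of $\PP\dv$ is smooth off the diagonal, and $\PP\dv(\kappa^2I)=0$. Hence $\PP\cN(V_1+w_m)\to\nabla(h-\tilde h)$ in $L^2_tH^k(B_r)$. Fix $m$ so that $V_2=V_1+w_m$ and $f=\PP\cN(V_2)$ satisfy $\|f\|_{L^2_tH^k(B_r)}\le\delta/2$. In $B_{R'}$ we have $V_2=V$ and $\curl f=0$.

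Let $\theta_n(t)$ equal $0$ on the intervals in the statement and $2$ elsewhere. Then $\int_0^t(\theta_n-1)f\,dt'\to0$ in $C_tH^j(\R^3)$ for every $j$. By the stability of strong solutions, for large $n$ the problem
\[
\PP\cN(V^n)=\theta_nf,\qquad V^n(0)=V_2(0),
\]
has a divergence free solution on $[0,\tau]$, and $V^n\to V_2$ in $C_tH^j(\R^3)$ for every $j$. It follows that $\partial_t(V^n-V_2)=(\theta_n-1)f+o(1)$ in $L^2_tH^k$. Thus $\|V^n-V\|_{k,r}\le\delta/2+o(1)$. The flow $V^n$ solves the equations in $B_{R'}$ and is free where $\theta_n=0$.

For large $n$, take $V'=V^n+\vartheta(t)(V(0)-V_1(0))$, where $\vartheta$ is smooth, $\vartheta(0)=1$, and $\vartheta=0$ for $t\ge\tau/2n$. The added term vanishes in $B_R$.
\end{proof}

\subsection{Matching the final state}

We use the local exact controllability theorem of Imanuvilov \cite{Im}; see also \cite{FI}. Let $B\subset\R^3$ be a ball and $O\subset B$ a nonempty open set. Let $\hat v$ be a smooth solution of the Navier--Stokes equations in $\overline B\times[0,T]$, with a force $f$ and zero boundary values. If $a\in H^1_0(B)$ is divergence free and close enough to $\hat v(0)$ in $H^1$, then there is a control $g\in L^2(O\times(0,T))$ for which the equations with force $f+g$, data $a$ and zero boundary values have a solution
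\[
v\in H^1(0,T;L^2(B))\cap L^2(0,T;H^2(B)),\qquad v(T)=\hat v(T).
\]
The solution is obtained there from the inverse mapping theorem. In particular it can be chosen so that $v\to\hat v$ in this space as $a\to\hat v(0)$ in $H^1$.

\begin{lemma}\label{lem.exact}
Let $U$ be a free flow on $[t_0,t_1]$, and let $0<R'<R$, $k\ge2$ and $\delta>0$. There is $\eta>0$ with the following property. If $a$ is smooth and divergence free on $\R^3$ and $\|a-U(t_0)\|_{H^{k+2}(B_R)}\le\eta$, then there is a flow $V$ that solves the equations in $B_{R'}$ and satisfies
\[
V(t_0)=a,\qquad V(t_1)=U(t_1),\qquad\|V-U\|_{k,R'}\le\delta .
\]
\end{lemma}

\begin{proof}
Fix $R''\in(R',R)$ and let $e=a-U(t_0)$. Apply the theorem just quoted with $B=B_{2R}$, $O=B_{2R}\setminus\overline{B_R}$, $\hat v=\cC_{R,3R/2}U$, and initial value $\hat v(t_0)+\cC_{R'',R}\,e$. The difference $y=v-\hat v$ vanishes at $t_1$, and it tends to zero in $H^1_tL^2\cap L^2_tH^2$ as $\eta\to0$.

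In $B_R$, both $v$ and $\hat v$ solve the unforced equations and have smooth initial values. Interior regularity for the vorticity equation therefore bounds $y$ in $L^2_tH^{j+2}$ and $\curl\partial_ty$ in $L^2_tH^{j-1}$ on smaller balls, for every $j$. Since $\partial_ty$ is divergence free and square integrable, $\|y\|_{j,R''}<\infty$ for every $j$. The same estimates show that $\|y\|_{k,R''}\to0$ as $\eta\to0$.

Let $\cC=\cC_{R',R''}$ and set $V=U+\cC y+\vartheta(t)(e-\cC e)$, where $\vartheta$ is smooth, $\vartheta(t_0)=1$ and $\vartheta(t_1)=0$. Then $V=v$ in $B_{R'}$, and $V$ has the required values at $t_0$ and $t_1$.
\end{proof}

\subsection{The iteration}

A \emph{window} for a flow is a compact time interval such that the flow is free near its right endpoint.

\begin{proposition}\label{prop.step}
Let $0<r<R$. There is $\lambda>1$, depending only on $r/R$, with the following property. Let $I$ be a window for a flow $U$ that solves the equations in $B_R$, and let $k\ge2$ and $\delta>0$. Then there is a flow $U'$ on $I$ that solves the equations in $B_{\lambda R}$, agrees with $U$ at both endpoints of $I$, and satisfies $\|U'-U\|_{k,r}\le\delta$. Moreover, $U'$ is free outside finitely many disjoint windows in $I$, whose total length is at most $\frac45|I|$.
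\end{proposition}

\begin{proof}
By the scaling of \eqref{NS} we may take $R=1$ and $I=[0,\tau]$. Let $d$ be as in Proposition \ref{prop.enlarge}, and put $\lambda=1+d/4$. Choose $\frac45\tau<\tau_1<\tau_2<\tau_3<\tau$ with $U$ free on $[\tau_1,\tau]$. Let $\eta$ be given by Lemma \ref{lem.exact} on $[\tau_2,\tau_3]$, for the radii $\lambda<1+d/2$ and the tolerance $\delta/2$.

On $[0,\tau_2]$, apply Proposition \ref{prop.enlarge} and then Lemma \ref{lem.free}, both with $k+2$ derivatives. We obtain a flow $U'$ that starts from $U(0)$ and solves the equations in $B_{1+d/2}$. It is within $\delta/2$ of $U$ in $\|\cdot\|_{k,r}$, and $\|U'(\tau_2)-U(\tau_2)\|_{H^{k+2}(B_{1+d/2})}\le\eta$. Continue it on $[\tau_2,\tau_3]$ by Lemma \ref{lem.exact}, and by $U$ on $[\tau_3,\tau]$.

As windows take $[\tau_2,\tau]$ and the intervals $[\frac{j-1}n\tau_2,\frac{j-1/4}n\tau_2]$ for $1\le j\le n$, with $n$ from Lemma \ref{lem.free}. Their total length is $\tau-\tau_2/4\le\frac45\tau$.
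\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm.runge}]
We may assume $k\ge2$. Let $\lambda$ be as in Proposition \ref{prop.step}, and put $U_0=U$ and $\cT_0=[0,\tau]$. Suppose that $U_n$ solves the equations in $B_{\lambda^nR}$ and is free outside a finite disjoint union $\cT_n$ of windows. Apply Proposition \ref{prop.step} in each of these windows, with radii $\lambda^nr<\lambda^nR$, and leave $U_n$ unchanged elsewhere. Since the endpoint values match, the result is a flow $U_{n+1}$ on $[0,\tau]$. It solves the equations in $B_{\lambda^{n+1}R}$ and is free outside a finite disjoint union of windows $\cT_{n+1}\subset\cT_n$. We have $|\cT_{n+1}|\le\frac45|\cT_n|$, and we can arrange that
\[
\|U_{n+1}-U_n\|_{k+n,\lambda^nr}\le2^{-n-1}\delta .
\]
Thus $U_n$ converges in every norm $\|\cdot\|_{j,a}$ to a flow $v$. This flow solves the equations in every ball, has the same endpoint values as $U$, and satisfies $\|v-U\|_{k,r}\le\delta$.

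The set $\cT=\bigcap_n\cT_n$ is compact and has measure zero. A compact interval disjoint from $\cT$ is disjoint from some $\cT_n$. On such an interval $v=U_n$, which is free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.smooth}]
Let $a=\cC_{R,2R}v_0$. By scaling, $\|a\|_{L^3}\le CR\|v_0\|_{L^\infty(B_{2R})}$. For small $R$, Kato's theorem \cite{Kato} therefore gives a free flow $w$ with data $a$ for all time. Let $\vartheta$ be smooth, with $\vartheta(0)=1$ and $\vartheta=0$ for $t\ge\varepsilon/2$. The flow $U=w+\vartheta(t)(v_0-a)$ on $[0,\varepsilon]$ satisfies the hypotheses of Theorem \ref{thm.runge}. Take the resulting solution on $[0,\varepsilon]$ and continue it by $w$.
\end{proof}

\section{Solutions with data in $L^2_{\loc}(\R^3)$}\label{sec.construction}

Fix $v_0$ and $\varepsilon$ as in Theorem \ref{thm.main}. Put $R_n=4^n$ and $\cC_n=\cC_{R_n,2R_n}$. Using dilates of a single cut-off function, we have $\|\cC_nz\|_{L^2}\le C_0\|z\|_{L^2(B_{2R_n})}$, with $C_0$ independent of $n$.

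\subsection{Solutions with jumps}

We first construct a field that solves the equations except for a sequence of jumps in time. The jumps occur at regular times, and they are supported farther and farther away as $t\to0$.

\begin{lemma}\label{lem.jumps}
There are a pair $(w,p)$, times $\varepsilon>s_1>s_2>\cdots\to0$, and disjoint intervals $[s_n-2\mu_n,s_n+2\mu_n]\subset(0,\varepsilon)$ with $\mu_n>0$, such that:
\begin{enumerate}
\item On each interval $(s_{n+1},s_n)$, and on each bounded subinterval of $(s_1,\infty)$, the pair $(w,p)$ solves \eqref{NS} and satisfies \eqref{LEI} and \eqref{pressure}. On these intervals $w\in L^\infty_tL^2(\R^3)\cap L^2_tH^1(\R^3)$.
\item $w$ is a free flow on $[s_n-2\mu_n,s_n]$ and on $[s_n,s_n+2\mu_n]$. Its one-sided values satisfy $w(s_n^+)=\cC_nw(s_n^-)$.
\item $(w,p)$ has the local bounds in item 1 of Definition \ref{def.suitable}, and $w(t)\to v_0$ in $L^2_{\loc}$ as $t\to0^+$.
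\end{enumerate}
\end{lemma}

\begin{proof}
For divergence free data in $L^2$, Leray's construction gives a weakly continuous solution with pressure \eqref{pressure}. It satisfies the global and local energy inequalities from the initial time to every later time; see \cite{Leray,LR}. Strong solutions have the same properties, and the properties survive concatenation. If the data has norm at most $M$, then on a time interval of length at most $T$,
\begin{equation}\label{flux}
\iint\big(|w|^2+|w|^3+|p|^{3/2}\big)\,dx\,dt\le C\big(M^2T+M^3T^{1/4}\big).
\end{equation}

Choose $\varphi_n\in C_c^\infty(B_{R_{n+1}})$ with $0\le\varphi_n\le1$, with $\varphi_n=1$ on $B_{2R_n}$, and with derivatives bounded uniformly in $n$. For these test functions, the right side of \eqref{LEI} is at most $C_1$ times the left side of \eqref{flux}, where $C_1\ge1$ is an absolute constant. Set
\[
M_n=C_0\big(\|v_0\|^2_{L^2(B_{R_{n+1}})}+1\big)^{1/2}.
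\]
Choose $T_1\le\varepsilon$ and $T_{n+1}\le T_n/2$ so that the right side of \eqref{flux}, with $M=M_{n+1}$ and $T=T_n$, is at most $2^{-n}/C_1$.

For each $N$ we construct $w^N$ with data $\cC_{N+1}v_0$ and with jumps at times $s_N^N<\dots<s_1^N$. Put $s^N_{N+1}=0$, and proceed by downward induction on $n$. Suppose that the value of $w^N$ just after $s^N_{n+1}$ has $L^2$ norm at most $M_{n+1}$, which is true for $n=N$. Continue $w^N$ by a Leray solution. By the energy inequality there is $\sigma\in(T_{n+1},\frac34T_n)$ with
\[
\|\nabla w^N(\sigma)\|_{L^2}^2\le2M_{n+1}^2/T_n .
\]
From time $\sigma$ on, follow the strong solution until $s_n^N=\sigma+\tau_n$. At that time apply $\cC_n$, and then follow the strong solution for a further time $\tau_n$. By the local theory in $H^1$, this is possible for some $\tau_n\le T_n/16$ that does not depend on $N$. All Sobolev norms of $w^N$ are bounded on $[s_n^N-\tau_n/2,s_n^N+\tau_n]$, uniformly in $N$.

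The jumps at the times $s_m^N$ with $m>n$ do not change $w^N$ in $B_{R_{n+1}}$. So we may add the local energy inequalities with test function $\varphi_n$. For $n\le j\le N$ and times $t$ up to the jump at $s_j^N$, this gives
\begin{equation}\label{local}
\int|w^N(t)|^2\varphi_n+2\int_0^t\!\!\int|\nabla w^N|^2\varphi_n\le\int|v_0|^2\varphi_n+2^{1-j}.
\end{equation}
Taking $j=n$ shows that the value just after $s_n^N$ has norm at most $M_n$. This closes the induction. After $s_1^N+\tau_1$ we continue by a Leray solution for all time.

Pass to a subsequence along which $s_n^N\to s_n$ for every $n$. Between the jumps, the energy bounds and the Aubin--Lions lemma give a further subsequence with $w^N\to w$ in $L^3_{\loc}$, $\nabla w^N\rightharpoonup\nabla w$ in $L^2$, and $p^N\rightharpoonup p$ in $L^{3/2}$. The equations, \eqref{LEI} and \eqref{pressure} pass to the limit, which proves item 1. The uniform Sobolev bounds on both sides of the jumps give item 2, with $\mu_n=\tau_n/8$.

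The bounds in item 3 follow from \eqref{flux}, \eqref{local} and item 1. In $B_{R_{n+1}}\times(0,s_n^N)$, each $w^N$ with $N\ge n$ is a distributional solution with data $v_0$. Together with \eqref{flux}, this shows that $w(t)\rightharpoonup v_0$ in $L^2_{\loc}$ as $t\to0^+$. By \eqref{local},
\[
\limsup_{t\to0^+}\int|w(t)|^2\varphi_n\le\int|v_0|^2\varphi_n ,
\]
so the convergence is strong.
\end{proof}

\subsection{Construction of suitable weak solutions}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $(w,p)$ be as in Lemma \ref{lem.jumps}, and let $J_n=[s_n-\mu_n,s_n+\mu_n]$. Choose a smooth $\vartheta_n$ with $\vartheta_n(s_n-\mu_n)=0$ and $\vartheta_n(s_n)=1$. On $J_n$ define
\[
U^{(n)}=\begin{cases}w-\vartheta_n(t)(w-\cC_nw),&t<s_n,\\ w,&t\ge s_n.\end{cases}
\]
By item 2 of the lemma, $U^{(n)}$ is continuous at $s_n$, and so it is a flow. It equals $w$ in $B_{R_n}$ and hence solves the equations there. It is free near the right endpoint of $J_n$, and it agrees with $w$ at both endpoints.

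Theorem \ref{thm.runge} gives a solution $v^{(n)}$ of \eqref{NS} on $\R^3\times J_n$ with the same endpoint values, for which $\|v^{(n)}-w\|_{3,R_n/2}$ is as small as we wish. Normalize its pressure $\pi^{(n)}$ to have the same mean over $B_1$ as $p$. In $B_{R_n/2}$ we have $\nabla(\pi^{(n)}-p)=\cN(w)-\cN(v^{(n)})$. We can therefore arrange that, on $B_{R_n/2}\times J_n$,
\begin{equation}\label{close}
\|v^{(n)}-w\|_{L^\infty}+\|\nabla(v^{(n)}-w)\|_{L^2}+\|\pi^{(n)}-p\|_{L^{3/2}}\le2^{-n}.
\end{equation}
Set $(v,\pi)=(v^{(n)},\pi^{(n)})$ on $J_n$ for each $n$, and $(v,\pi)=(w,p)$ at all other times.

On each interval $[s_n-2\mu_n,s_n+2\mu_n]$, the field $v$ is a flow that solves the equations in $\R^3$. Off the intervals $J_n$, it is described by item 1 of Lemma \ref{lem.jumps}. Since \eqref{NS} and \eqref{LEI} are local in time, both hold on $\R^3\times(0,\infty)$.

Let $K$ be compact. For all but finitely many $n$ we have $K\subset B_{R_n/2}$, so that \eqref{close} applies on $K\times J_n$. On each of the remaining intervals $J_n$, $v$ is a flow and $\pi\in L^2_tL^\infty(K)$. Item 3 of Lemma \ref{lem.jumps} now gives the bounds in Definition \ref{def.suitable} and the convergence $v(t)\to v_0$ in $L^2(K)$.

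Finally, let $\cT$ be the union of $\{0\}$ and the exceptional sets that Theorem \ref{thm.runge} provides in the intervals $J_n$. It is a compact subset of $[0,\varepsilon]$ of measure zero. Any compact interval in $(0,\infty)\setminus\cT$ is a finite union of intervals on which $v$ is either free or equal to $w$. On each of these, $v$ lies in the energy class on $\R^3$, and $\pi$ is given by \eqref{pressure} up to a function of time.
\end{proof}

\end{document}
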